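\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\parrafo}[1]{\medskip\noindent\emph{#1}\;\;}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\sV}{\mathsf V}
\newcommand{\sN}{\mathsf N}
\newcommand{\sh}{\mathsf h}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fr}{\mathfrak r}
\newcommand{\mf}{m^{\mathrm f}}
\DeclareMathOperator{\sgn}{sgn}
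\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cay}{Cay}

\title{\textsc{Soliton heights and the equation of state\\ of the McCoy--Wu model}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the planar Ising model with random couplings that are constant along columns, and the quantum Ising chain with random couplings, in a small uniform magnetic field $H$. D.~S.~Fisher predicted that near the critical point the mean magnetization is asymptotic to $\mu\,|\log H|^{-\theta}\cM(\delta|\log H|)$. Here $\theta=(3-\sqrt5)/2$, $\delta$ is the distance to criticality, and $\cM$ is an explicit universal function.

We prove this equation of state in both models, on both sides of the transition, for bounded iid disorder of any strength. In particular we obtain the critical isotherm.

The magnetization is controlled by the solitons of the walk of logarithmic couplings. When the walk is read by soliton height, its extrema give two independent telegraph processes, and $\cM$ is computed from a survival probability for their sum.
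\end{abstract}

\tableofcontents

\section{Introduction}

The McCoy--Wu model \cite{MW} is the Ising model on $\mathbb Z^2$ with random couplings that are repeated along each column. Its anisotropic limit is the random transverse-field Ising chain. They are the standard examples of a phase transition governed by disorder. In zero magnetic field both reduce to free fermions, but a field acting on all spins destroys this structure.

Fisher \cite{F92,F95} analysed these models with a non-rigorous renormalization that eliminates the strongest coupling at each step. One outcome was a closed formula for the mean magnetization as a function of the field and of the distance to criticality. The review \cite{IM} singles out this prediction, because no such formula is known for the homogeneous model. There the critical isotherm is of order $H^{1/15}$, by Camia, Garban and Newman \cite{CGN}. For the disordered models we know of no published proof of Fisher's formula, nor of the order of the critical isotherm.

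In this paper we prove the formula. Let $(J_x)_{x\in\mathbb Z}$ and $(J'_x)_{x\in\mathbb Z}$ be independent iid sequences, not both deterministic, with values in a compact subset of $(0,\infty)$. The \emph{classical model} has weight
\[
\exp\sum_{x,y}\bigl(\beta J_x\sigma_{x,y}\sigma_{x+1,y}+\beta J'_x\sigma_{x,y}\sigma_{x,y+1}+H\sigma_{x,y}\bigr).
\]
The \emph{quantum model} is the ground state of $-\sum_x(\beta J_xZ_xZ_{x+1}+J'_xX_x+HZ_x)$, where $X_x,Z_x$ are Pauli matrices. Put
\begin{equation}\label{tk}
(t_{2x},t_{2x+1}):=\begin{cases}(e^{-2\beta J'_x},\ \tanh\beta J_x)&\text{classical},\\ (J'_x,\ \beta J_x)&\text{quantum},\end{cases}
\qquad \xi:=\log\frac{t_1}{t_2},\qquad \delta:=\frac{\EE\xi}{\operatorname{Var}\xi}.
\end{equation}
The critical point $\beta_c$ is the unique zero of $\EE\xi$, and $\delta$ is asymptotic to a positive multiple of $\beta-\beta_c$. Let $\phi:=(1+\sqrt5)/2$ and $\theta:=2-\phi$. We show in Theorem~\ref{main} that the magnetization $m$ at the origin satisfies
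\begin{equation}\label{eos}
\EE\,m(\beta,H)\sim\mu\,\bigl(\log\tfrac1H\bigr)^{-\theta}\cM(\gamma)\qquad\text{as } H\downarrow0,\quad \delta\log\tfrac1H\to\gamma\in\RR.
\end{equation}
Only the constant $\mu\in(0,\infty)$ depends on the model and on the law of the disorder. The scaling function is
\begin{align}
\cM(\gamma)&:=\frac{\gamma^2\alpha(\gamma)}{\sinh^2\gamma}+\frac{e^{\gamma}}{\sinh\gamma}\bigl(\phi\gamma\alpha(\gamma)+\gamma^2\alpha'(\gamma)\bigr),\label{cM}\\
\alpha(\gamma)&:=\Bigl(\frac z{2\gamma}\Bigr)^{\phi}\,{}_2F_1(\phi,\phi;2\phi;z),\qquad z:=1-e^{-2\gamma}.\notag
\end{align}
Up to a constant, $\alpha(\gamma)=|\gamma|^{-\phi}Q_{\phi-1}(\coth|\gamma|)$ with $Q$ a Legendre function. So \eqref{cM} is Fisher's function; his $\delta$ has the opposite sign. The higher moments of $m$ obey the same law with other constants. We do not compute $\mu$, and we do not treat unbounded disorder or the regimes $|\gamma|\to\infty$.

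The method is related to the slot decomposition of Armend\'ariz, Blanc, Ferrari and Gabrielli \cite{ABFG}, which extends \cite{FNRW}. There a zig-zag walk is dismantled by repeatedly cutting out its shortest run. Each cut yields a soliton, and the solitons, recorded by height and insertion point, form a Poisson process. For the walk with steps $\xi$, this cutting is Fisher's rule.

We do not renormalize the Hamiltonian. We prove deterministic bounds which say, roughly, that $m$ is of order one unless the origin is covered by the run of a large soliton of height below $\log(1/H)$. The field is bounded above by concavity. It is bounded below by keeping it on only two columns, chosen from the walk, where it acts as a boundary coupling. We then use the height as time, and the Markov property turns the probability of the event above into the solution of a second order differential equation.

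Several earlier works are close to ours. McCoy \cite{McCoy} studied the boundary magnetization in a boundary field. Comets, Giacomin and Greenblatt \cite{CGG} analysed rigorously the continuum approximation of the zero field free energy. Chelkak, Hongler and Mahfouf \cite{CHM} expressed the zero field magnetization of a layered model by determinants, and Lemma~\ref{ff}(i) is a formula of the same kind. The exponent $\theta$ also governs the sign changes in Sinai's model. This was predicted by Le Doussal, Monthus and Fisher \cite{LMF}, proved for driftless Brownian potentials by Cheliotis \cite{Ch} using \cite{NP}, and applied to random walks by Devulder \cite{De}. Collin, Giacomin and Hu \cite{CGH} justified a renormalization of the same type for the classical random field chain. Lemma~\ref{ladder} is a discrete form of the Kac--Krein estimates for strings \cite{KW}, and the decomposition of Brownian motion by its range was studied by Vallois \cite{Va}.

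In Section~\ref{s2} we bound the magnetization, in a fixed environment, by functionals of two walks. In Section~\ref{s3} we describe these functionals through soliton heights and compute the survival probability. In Section~\ref{s4} we prove the equation of state. The free fermion algebra is in Appendix~\ref{app}.

\section{Strips and ladders}\label{s2}

This section is deterministic. We first estimate the magnetization of a strip in zero field, and then compare the model in a field with suitable strips.

Throughout, $\beta$ stays in a small compact neighbourhood of $\beta_c$, so that $|\xi|\le b$ for a constant $b$. The letters $c,C$ denote positive constants that are uniform in $\beta$ and in the environment. We write $\Gamma:=\log(1/H)$ and assume $\Gamma\ge1$.

\subsection{Strips, walks and continued fractions}

\parrafo{Strips.} The strip $(n_-,n_+)$ consists of the columns $-n_-\le x\le n_+$, of infinite height. In the quantum model a column is a site. In the \emph{plus strip} the two adjacent columns are frozen to $+1$, and in the \emph{free strip} they are deleted.

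By Griffiths' inequalities, the magnetization at the origin increases with each horizontal coupling and with the field on each column. By the GHS inequality \cite{GHS} it is concave in $H\ge0$. Both facts pass to the quantum model, which is the limit of classical ones with horizontal couplings $\epsilon\beta J_x$, field $\epsilon H$ and $t_{2x}=\epsilon J'_x$. As $n_\pm\to\infty$, the magnetizations of the plus strips decrease to a limit $m^+$, and those of the free strips increase to a limit $\mf\le m^+$. We write $M$ for the magnetization of a plus strip in zero field.

\parrafo{Walks.} Define the independent random walks
\[
S^\pm_0:=0,\qquad S^\pm_j:=\sum_{i=1}^j\log\frac{t_{\pm(2i-1)}}{t_{\pm2i}}.
\]
Their steps have the law of $\xi$.

\parrafo{Ladders.} For $k\ge1$ let $\kappa_k:=1-t_k^2$ in the classical model and $\kappa_k:=1$ in the quantum model, and let $\kappa_0:=1$. Put
\begin{equation}\label{ck}
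c_{2j}:=\kappa_{2j}\,e^{2S^+_j},\qquad c_{2j+1}:=\kappa_{2j+1}\,t_{2j+1}^{-2}\,e^{-2S^+_j}.
\end{equation}
For $s>0$ define
\begin{equation}\label{cf}
f_+(s):=\cfrac1{s+\cfrac{t_1^2}{\kappa_1s+\cfrac{t_2^2}{\kappa_2s+\cdots}}}
=\cfrac1{sc_0+\cfrac1{sc_1+\cfrac1{sc_2+\cdots}}}\,,
\end{equation}
where the fractions stop at index $2n_++1$. Define $f_-$ in the same way from $(t_{-k})_{k\ge1}$ and $n_-$, and set $P:=f_+f_-$. Write $\fc_n:=\sum_{j\le n}c_{2j}$ and $\fr_n:=\sum_{j\le n}c_{2j+1}$, with $\fr_{-1}:=0$.

\begin{lemma}[Ladder bounds]\label{ladder}
For $0\le n\le n_+$,
\begin{equation}\label{lad}
\frac1{f_+}\le s\fc_n+\frac1{s\fr_n},\qquad f_+\le s\fr_{n-1}+\frac1{s\fc_n},\qquad f_+\le s\fr_{n_+}.
\end{equation}
In particular $f_+\le1/s$. If $\tilde f_+$ is obtained by appending positive coefficients to \eqref{cf}, then
\begin{equation}\label{ext}
1\le\tilde f_+/f_+\le1+(s^2\fc_{n_+}\fr_{n_+})^{-1}.
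\end{equation}
\end{lemma}

\begin{proof}
Join each node $j\in\{0,\dots,n_+\}$ to the ground by a conductance $sc_{2j}$, and to node $j+1$ by a resistance $sc_{2j+1}$. Node $n_++1$ is the ground. Then $f_+$ is the resistance from node $0$ to the ground.

The first bound is Dirichlet's principle, for the potential that drops from $1$ at node $0$ to $0$ at node $n+1$ in proportion to the resistances. The second is Thomson's principle, for the unit flow that leaves through the first $n+1$ conductances in proportion to their values. The third uses the flow through all the resistances.

An extension adds some $\zeta\ge0$ to the last resistance. Hence $\tilde f_+=(a_{11}\zeta+a_{12})/(a_{21}\zeta+a_{22})$, where
\[
(a_{ik})=\prod_{j=0}^{n_+}\begin{pmatrix}1&0\\ sc_{2j}&1\end{pmatrix}\begin{pmatrix}1&sc_{2j+1}\\0&1\end{pmatrix}.
\]
This matrix has determinant $1$, so $1\le\tilde f_+/f_+\le1+1/(a_{12}a_{21})$. Finally $a_{12}\ge s\fr_{n_+}$ and $a_{21}\ge s\fc_{n_+}$.
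\end{proof}

\subsection{Magnetization in zero field}

In this subsection the couplings $t_k$, $k\ne0$, are arbitrary positive numbers, smaller than $1$ in the classical model. Let $\sL$ and $\sR$ be the Euclidean spaces with bases $(e_k)_{-2n_--1\le k\le0}$ and $(e_k)_{1\le k\le2n_++2}$. On $\sL\oplus\sR$ define
\[
\chi e_k:=(-1)^ke_k,\qquad E_k:=e_ke_{k+1}^T+e_{k+1}e_k^T,\qquad \sh:=\sum_kt_kE_k.
\]
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Free fermions]\label{ff}
There are invertible symmetric matrices $\sA_\sL$ on $\sL$ and $\sA_\sR$ on $\sR$, anticommuting with $\chi$, and vectors $\su=\chi\su\in\sL$, $\sv=-\chi\sv\in\sR$, with the following properties. The pair $(\sA_\sL,\su)$ depends only on the couplings $t_k$ with $k<0$, and
\[
\sA:=\sA_\sL\oplus\sA_\sR+t_0(\su\sv^T+\sv\su^T)
\]
is invertible. Moreover:

(i) $M=|\det\Sigma_{\sL\sL}|^{1/2}$, where $\Sigma:=\sgn\sA$.

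(ii) For $\eta>0$, the function $a_\sR(\eta):=\eta\,\sv^T(\sA_\sR^2+\eta^2)^{-1}\sv$ equals $f_+(\eta)$ in the quantum model. In the classical model it equals $\sqrt{1-s^2}\,f_+(s)$, with $s=\eta/\sqrt{1+\eta^2}$. The same holds for $a_\sL$ and $f_-$.

(iii) The derivative at $H=0$ of the magnetization of the plus strip is at most $4(n_-+n_++1)\|\sh^{-1}\|$.
\end{lemma}

\begin{proposition}[Three bounds]\label{three}
For every plus strip,
\begin{align}
M&\le C\,P(s)^{-1/2},\qquad 0<s\le1/2,\label{up}\\
M&\ge\exp\Bigl(-C(1+\sup P)\int_0^\infty P(s)\frac{ds}s\Bigr).\label{low}
\end{align}
If a second strip, with data $M'$ and $P'$, has the same $t_0$ and coincides with the first on one side of the origin, then
\begin{equation}\label{lip}
|M-M'|\le C\int_0^\infty|P(s)-P'(s)|\frac{ds}s.
\end{equation}
\end{proposition}

\begin{proof}
Let $\rho:=t_0^2a_\sL a_\sR$ and $w:=\rho/(1+\rho)$. In the quantum model $\rho=t_0^2P$. In the classical model $\rho(\eta)=t_0^2(1-s^2)P(s)$ and $\rho\,d\eta/\eta=t_0^2P\,ds/s$. It is therefore enough to prove the three bounds with $\rho$ and $d\eta/\eta$ in place of $P$ and $ds/s$.

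Put $p:=(\sA_\sL-i\eta)^{-1}\su$ and $p':=(\sA_\sR-i\eta)^{-1}\sv$. Anticommutation with $\chi$ gives
\[
\su^Tp=ia_\sL,\qquad \sv^Tp'=ia_\sR,\qquad \|p\|^2=-p^T\chi p=a_\sL/\eta,\qquad \|p'\|^2=a_\sR/\eta.
\]
By Schur's complement formula, the blocks of $\mathsf G:=(\sA-i\eta)^{-1}$ are
\begin{equation}\label{schur}
\mathsf G_{\sL\sL}=(\sA_\sL-i\eta)^{-1}+\frac{iw}{a_\sL}\,pp^T,\qquad \mathsf G_{\sL\sR}=-\frac{t_0}{1+\rho}\,p\,p'^T.
\end{equation}

\emph{Upper bound.} The symmetric matrix $\mathsf W:=\eta\chi\operatorname{Im}\mathsf G=\eta^2\chi(\sA^2+\eta^2)^{-1}$ anticommutes with $\Sigma$. Since $\sA_\sL$ is invertible and anticommutes with $\chi$, the first term of $\mathsf G_{\sL\sL}$ does not contribute to the trace of $\mathsf W_{\sL\sL}$. So \eqref{schur} gives, with $\|\cdot\|_1$ the trace norm,
\[
\Tr\mathsf W_{\sL\sL}=-\frac\rho{1+\rho},\qquad \|\mathsf W_{\sL\sR}\|_1\le\frac{\sqrt\rho}{1+\rho}.
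\]
Let $\sigma$ be the least singular value of $\Sigma_{\sL\sL}$. If $\sigma>0$, multiply the identity
\[
\Sigma_{\sL\sL}\mathsf W_{\sL\sL}+\mathsf W_{\sL\sL}\Sigma_{\sL\sL}=-\Sigma_{\sL\sR}\mathsf W_{\sR\sL}-\mathsf W_{\sL\sR}\Sigma_{\sR\sL}
\]
by $\Sigma_{\sL\sL}^{-1}$ and take the trace. We get $|\Tr\mathsf W_{\sL\sL}|\le\|\mathsf W_{\sL\sR}\|_1/\sigma$, that is, $\sigma\le\rho^{-1/2}$. The eigenvalues of $\Sigma_{\sL\sL}$ lie in $[-1,1]$ and come in opposite pairs. Hence $M\le\sigma\le\rho^{-1/2}$.

\emph{A determinant formula.} We have $\Sigma=\frac2\pi\int_0^\infty\operatorname{Re}\mathsf G\,d\eta$, so that
\[
\Sigma_{\sL\sL}=\sgn\sA_\sL-\frac2\pi\int_0^\infty\frac w{a_\sL}\operatorname{Im}(pp^T)\,d\eta.
\]
Let $\sL_\pm$ be the eigenspaces of $\chi$ in $\sL$. Then $\operatorname{Re}p\in\sL_-$ and $\operatorname{Im}p\in\sL_+$, and $M$ is the modulus of the determinant of the block of $\Sigma_{\sL\sL}$ from $\sL_+$ to $\sL_-$. Compose this block with the isometry $\sgn\sA_\sL$, and conjugate by $\mathsf E^{1/2}$, where $\mathsf E$ is the restriction of $|\sA_\sL|$ to $\sL_+$. This gives $M=|\det(1-\sN)|$, with
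\[
\sN:=\frac2\pi\int_0^\infty\frac{\eta w}{a_\sL}\,\mathsf z\mathsf z^T\,d\eta,\qquad \mathsf z:=\mathsf E^{1/2}(\mathsf E^2+\eta^2)^{-1}\su.
\]
By Cauchy--Schwarz, $\mathsf z\mathsf z^T\le(a_\sL/\eta)\,\mathsf E(\mathsf E^2+\eta^2)^{-1}$ as quadratic forms. Therefore $0\le\sN\le\sup w<1$. Since $\mathsf E(\mathsf E^2+\eta^2)^{-1}\le1/(2\eta)$, we also have $\|\mathsf z\|^2\le a_\sL/(2\eta^2)$, and so $\Tr\sN\le\frac1\pi\int w\,d\eta/\eta$.

\emph{Lower bound and stability.} It follows that $\log M\ge-\Tr\sN/(1-\sup w)$, which is the lower bound. For the last bound we may assume, by reflection, that the left sides coincide. Then only $w$ changes in $\sN$, and $\|\sN-\sN'\|_1\le\frac1\pi\int|w-w'|\,d\eta/\eta$. The determinant is $1$-Lipschitz in trace norm on contractions, and $|w-w'|\le|\rho-\rho'|$.
\end{proof}

\subsection{Magnetization in a field}

The range of a path is its maximum minus its minimum. For $\ell\ge1$, let $\nu_\pm(\ell)$ be the first $n$ such that $S^\pm_0,\dots,S^\pm_n$ has range at least $\ell$. Let $\bar S^\pm(\ell)$ and $\underline S^\pm(\ell)$ be the maximum and minimum up to that time, and put
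\[
Y^S_\pm:=\bar S^\pm+\underline S^\pm,\qquad D^S:=\tfrac12(Y^S_++Y^S_-),\qquad \nu:=\nu_++\nu_-+2.
\]
Since $\ell\le\bar S^\pm-\underline S^\pm\le\ell+b$,
\begin{equation}\label{mid}
2\bar S^\pm(\ell)=Y^S_\pm(\ell)+\ell+O(1),\qquad 2\underline S^\pm(\ell)=Y^S_\pm(\ell)-\ell+O(1).
\end{equation}
Denote by $M_\ell$ the zero field magnetization of the plus strip $(\nu_-(\ell),\nu_+(\ell))$.

\begin{proposition}[Upper bound in a field]\label{fup}
For every $\ell\ge1$,
\[
M_\ell\le C\nu(\ell)\,e^{D^S(\ell)},\qquad m^+\le M_\ell+C\nu(\ell)^2\exp\bigl(\ell+\max\{0,-D^S(\ell)\}-\Gamma\bigr).
\]
\end{proposition}

\begin{proof}
Take $s=e^{-\ell}$ and $n=\nu_\pm(\ell)$ in the first inequality of \eqref{lad}. By \eqref{ck} and \eqref{mid} we get $1/f_\pm(s)\le C\nu(\ell)e^{Y^S_\pm(\ell)}$. Then \eqref{up} gives the first bound.

By Griffiths' inequalities, concavity in $H$ and Lemma~\ref{ff}(iii),
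\[
m^+\le M_\ell+4H\nu(\ell)\|\sh^{-1}\|.
\]
The nonzero entries of $\sh^{-1}$ have the form $\pm\, t_{i+1}t_{i+3}\cdots t_{j-1}/(t_it_{i+2}\cdots t_j)$, with $i\le j$ odd. If $i$ and $j$ have the same sign, such an entry is at most $Ce^{\ell}$ in modulus. Otherwise it is at most $Ce^{-\underline S^+-\underline S^-}\le Ce^{\ell-D^S(\ell)}$. The matrix has $2\nu(\ell)$ rows, and the second bound follows.
\end{proof}

Let $n^*_\pm$ be the first time at which $S^\pm$ takes the value $\bar S^\pm(\Gamma)$.

\begin{proposition}[Lower bound in a field]\label{flow}
Let $1\le\ell_0\le\Gamma/4$. Assume that $n^*_\pm>\nu_\pm(4\ell_0)$ for both signs, and that
\begin{equation}\label{margin}
\nu(\ell)^2e^{-2D^S(\ell)}\le e^{-\sqrt\ell},\qquad \ell_0\le\ell\le\Gamma.
\end{equation}
Then $\mf\ge M_{4\ell_0}-Ce^{-\sqrt{\ell_0}/2}$. Moreover $\mf\ge c(\ell_0)$, for a constant $c(\ell_0)>0$ that does not depend on $H$.
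\end{proposition}

\begin{proof}
Take the free strip $(n^*_-,n^*_+)$ and keep the field only on its two outer columns. This is a plus strip in zero field, in which the two outermost couplings $t_{\pm(2n^*_\pm+1)}$ are replaced by $\tanh H$, or by $H$ in the quantum model. Denote its data by $\tilde M,\tilde f_\pm,\tilde P$. By Griffiths' inequalities, $\mf\ge\tilde M$.

For $1\le\ell\le\Gamma$, use the second inequality of \eqref{lad} with $n=\min\{\nu_+(\ell),n^*_+\}$. It does not involve the modified coupling, and the maximum of $S^+$ up to time $n$ is $\bar S^+(\ell)$. Hence
\[
\tilde f_+(e^{-\ell})\le C\nu(\ell)e^{-\ell-2\underline S^+(\ell)}+Ce^{\ell-2\bar S^+(\ell)}\le C\nu(\ell)e^{-Y^S_+(\ell)}.
\]
For $\ell\ge\Gamma$, use the third inequality. The modified coefficient is at most $Ce^{2\Gamma-2\bar S^+(\Gamma)}$, so
\[
\tilde f_+(e^{-\ell})\le C\nu(\Gamma)e^{-Y^S_+(\Gamma)-(\ell-\Gamma)}.
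\]
The same bounds hold for $\tilde f_-$. With \eqref{margin} and $\tilde f_\pm\le1/s$ we obtain
\[
\tilde P(e^{-\ell})\le Ce^{-\sqrt\ell}\quad(\ell\ge\ell_0),\qquad \tilde P(e^{-\ell})\le e^{2\ell}\quad(\ell\in\RR).
\]
Now \eqref{low} gives $\tilde M\ge c(\ell_0)$.

Let $f_\pm$ and $P$ belong to the strip that defines $M_{4\ell_0}$. Its ladders satisfy $\fc\,\fr\ge ce^{8\ell_0}$, and the $\tilde f_\pm$ extend them. By \eqref{ext}, $f_\pm\le\tilde f_\pm$, and
\[
(\tilde P-P)(e^{-\ell})\le Ce^{4\ell-8\ell_0},\qquad \ell\le\ell_0.
\]
Changing one side at a time in \eqref{lip}, we conclude that
\[
|M_{4\ell_0}-\tilde M|\le C\int_{-\infty}^{\ell_0}e^{4\ell-8\ell_0}d\ell+C\int_{\ell_0}^\infty e^{-\sqrt\ell}d\ell\le Ce^{-\sqrt{\ell_0}/2}.\qedhere
\]
\end{proof}

\section{Soliton heights}\label{s3}

By the last two propositions, what matters is whether $D^S$ stays positive up to height $\Gamma$. We now replace $D^S$ by a process for which this probability can be computed exactly.

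\subsection{Brownian embedding}

Let $\lambda=\lambda(\beta)$ be the nonzero root of $\EE e^{-2\lambda\xi}=1$, with $\lambda(\beta_c):=0$. A Taylor expansion gives $\lambda=\delta+O(\delta^2)$. Fix $K>0$. From now on we assume
\begin{equation}\label{window}
|\lambda|\,\Gamma\le K,
\end{equation}
and constants may depend on $K$. Put
\[
h(x):=\frac{1-e^{-2\lambda x}}{2\lambda},\qquad r(x):=\frac{e^{2\lambda x}-1}{2\lambda},
\]
both equal to $x$ when $\lambda=0$.

Let $B_\pm$ be independent Brownian motions with drift $\lambda$. Their scale function is $h$. The variable $h(\xi)$ is centered, so its law is a mixture of centered two point laws. Skorokhod's embedding therefore gives stopping times $T^\pm_j$ such that $S^\pm_j=B_\pm(T^\pm_j)$, and $|B_\pm-S^\pm_j|\le b$ on $[T^\pm_j,T^\pm_{j+1}]$. The individual couplings are sampled from the steps using independent auxiliary variables. All auxiliary variables, and $t_0$, are included in the filtrations at time zero.

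Let $\tau_\pm(\ell)$ be the infimum of the times at which the range of $B_\pm$ exceeds $\ell$. Let $\cG_\ell$ be the $\sigma$-field generated by the two motions up to these times, together with the auxiliary variables. Let $Y_\pm(\ell)$ be the sum of the maximum and the minimum of $B_\pm$ at time $\tau_\pm(\ell)$. Set $v_\pm(\ell):=1$ if $B_\pm$ is then at its maximum, and $v_\pm(\ell):=-1$ if it is at its minimum. Define
\[
D:=\tfrac12(Y_++Y_-),\qquad v:=\tfrac12(v_++v_-)\in\{1,0,-1\}.
\]
Then $D(0)=0$ and $D'=v$ almost everywhere.

At time $T^\pm_{\nu_\pm(\ell)}$ the Brownian extrema are within $b$ of those of the walk, and the Brownian range lies in $[\ell,\ell+3b]$. One step later it is at most $\ell+4b$. Hence
\begin{equation}\label{embed}
|D^S(\ell)-D(\ell)|\le4b,\qquad \nu(\ell)\text{ and }M_\ell\text{ are $\cG_{\ell+4b}$-measurable}.
\end{equation}
Let $1\le\ell\le\Gamma$. Up to time $\nu_\pm(\ell)$, the martingale $h(S^\pm_j)$ is bounded by $C\ell$, and its increments have conditional variance at least $c$. So
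\begin{equation}\label{wald}
\EE\nu(\ell)\le C\ell^2.
\end{equation}

\begin{remark}[Solitons over the origin]\rm
Glue $B_+(x)$, $x\ge0$, to $-B_-(-x)$, $x\le0$. At height $\ell$ each half has explored an interval of values of length $\ell$, and $D(\ell)$ is the difference of their centers. When $D$ crosses zero the intervals coincide. There is then a maximum on one side of the origin and a minimum on the other, at vertical distance $\ell$, and each is followed outwards by a return of size at least $\ell$. Once the lower solitons are cut out, this pair bounds a run that is shorter than its two neighbours. Thus $D$ changes sign at the heights of the solitons whose run covers the origin.
\end{remark}

\subsection{Poisson law and telegraph processes}

Suppose that $B_+$ has range $\ell$ and is at its minimum. Label its later excursions above the running minimum by the additional depth $u$ at which they start, and by the height $y$ of their largest soliton. These points form a Poisson process with intensity $du\,q(y)\,dy$, where $q(y)=\lambda^2/\sinh^2(\lambda y)$. When $\lambda>0$ there are also infinite excursions, at rate $2\lambda$. This is It\^o's excursion law, and $q$ is the Brownian limit of the slot intensity found in \cite[Section 3.2.1]{ABFG}.

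The old maximum is overtaken at the first point with $y>\ell+u$. So $v_+$ jumps at a rate equal to the mass above $\ell$, which is $r'(\ell)/r(\ell)$. Only void probabilities are needed for this, and we compute them directly.

\begin{lemma}[Telegraph processes]\label{tele}
In the filtration $(\cG_\ell)_{\ell>0}$, the processes $v_+$ and $v_-$ are independent and Markov. Each jumps from $1$ to $-1$ at rate $1/r(\ell)$, and from $-1$ to $1$ at rate $r'(\ell)/r(\ell)$. For $\ell\le\Gamma$, both $D(\ell)$ and the maximum of $B_\pm$ at time $\tau_\pm(\ell)$ have densities bounded by $C/\ell$.
\end{lemma}

\begin{proof}
If $v_+(\ell)=1$, there is no jump before $\ell'$ when $B_+$ rises by $\ell'-\ell$ before it falls by $\ell$. By the strong Markov property, this has conditional probability $h(\ell)/h(\ell')$, and $h'/h=1/r$. The other rate follows on changing $\lambda$ to $-\lambda$.

The maximum at time $\tau_+(\ell)$ is at least $y\in[0,\ell]$ when $B_+$ hits $y$ before $y-\ell$. This has probability $h(\ell-y)/h(\ell)$, which gives the bound on its density. Finally $Y_+(\ell)$ is twice this maximum minus $\ell$, and it is independent of $Y_-(\ell)$.
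\end{proof}

\subsection{Survival probability}

Let $0<\Lambda\le\Gamma$. Let $F$ be the solution of
\begin{equation}\label{ode}
r^2F''-2rF'+F=0\quad\text{on }(0,\Lambda],\qquad F(\Lambda)=1,\quad F'(\Lambda)=0,
\end{equation}
extended by $F=1$ on $(\Lambda,\infty)$. With $F$ and its derivatives evaluated at $d+\ell$, define
\begin{equation}\label{pv}
p_1(d,\ell):=F,\qquad p_0(d,\ell):=F-r(\ell)F',\qquad p_{-1}(d,\ell):=F-2r(\ell)F'+r(\ell)^2F''.
\end{equation}

\begin{proposition}[Exact survival probability]\label{surv}
For $0<\ell<\Lambda$, almost surely on $\{D(\ell)>0\}$,
\[
\PP\bigl(D>0\text{ on }[\ell,\Lambda]\,\big|\,\cG_\ell\bigr)=p_{v(\ell)}(D(\ell),\ell).
\]
\end{proposition}

\begin{proof}
For any smooth $F$, the functions \eqref{pv} satisfy
\begin{align*}
(\partial_\ell+\partial_d)p_1+\tfrac2r(p_0-p_1)&=0,\\
\partial_\ell p_0+\tfrac{r'}r(p_1-p_0)+\tfrac1r(p_{-1}-p_0)&=0,\\
(\partial_\ell-\partial_d)p_{-1}+\tfrac{2r'}r(p_0-p_{-1})&=0,
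\end{align*}
as one checks by substitution. By Lemma~\ref{tele}, these are the backward equations of $(D,v)$.

Our $F$ is $C^1$, and $F''$ has a jump at $\Lambda$. The jump is harmless. While $v=-1$, the argument $D(\ell)+\ell$ is constant, and almost surely different from $\Lambda$. While $v\ne-1$, it increases strictly, and $p_0,p_1$ are continuous and piecewise $C^1$. Hence $p_v(D,\cdot)$, stopped at the first zero of $D$ after $\ell$, is a bounded martingale on $[\ell,\Lambda]$.

At that zero $v=-1$ almost surely, since a hitting time of the continuous process $D$ is almost surely not a jump time of $v$. The martingale vanishes there, by \eqref{ode}. If $D$ stays positive, then $D(\Lambda)+\Lambda>\Lambda$ and the final value is $1$.
\end{proof}

Let $g_v$ be given by \eqref{pv} with $F(x)=x^\theta$ and $r(\ell)=\ell$. Since $\theta^2-3\theta+1=0$, we have $0<g_v(d,\ell)\le(2\ell)^\theta$ for $0<d\le\ell$.

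\begin{lemma}[The scaling function]\label{scal}
The function $\cM$ is continuous and positive. Uniformly in $0<d\le\ell\le\Lambda/4$,
\begin{equation}\label{asym}
p_v(d,\ell)=\frac{\cM(\lambda\Lambda)}{\sqrt5}\,\Lambda^{-\theta}g_v(d,\ell)+O\bigl((\ell/\Lambda)^{\theta+1}\bigr).
\end{equation}
In particular, for all $0<\ell\le\Lambda$,
\begin{equation}\label{sb}
\PP\bigl(D>0\text{ on }[\ell,\Lambda]\,\big|\,\cG_\ell\bigr)\le C(\ell/\Lambda)^\theta.
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $\Lambda=1$, with $\gamma=\lambda\Lambda\in[-K,K]$ in place of $\lambda$. Equation \eqref{ode} has a regular singular point at $0$, with exponents $\theta$ and $1+\phi=\theta+\sqrt5$. Their difference is not an integer, and the coefficients are analytic in $(x,\gamma)$. By the Frobenius method there is $A=A(\gamma)$ such that
\[
\bigl|x^i\partial_x^i(F-Ax^\theta)\bigr|\le Cx^{\theta+1},\qquad i=0,1,2,\quad 0<x\le1.
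\]
Since $r(\ell)=\ell+O(\ell^2)$, this gives \eqref{asym} with $A$ as the constant.

To compute $A$, put $z=1-e^{-2\gamma x}$ and $\vartheta=z\partial_z$. Then $r\partial_x=\vartheta$ and $r'=1/(1-z)$, so the equation becomes
\[
(\vartheta^2-3\vartheta+1)F=z(\vartheta-1)^2F.
\]
Its solution asymptotic to $x^{1+\phi}$ is
\[
G(x)=\Bigl(\frac z{2\gamma}\Bigr)^{1+\phi}{}_2F_1(\phi,\phi;2\phi;z)=h(x)\,x^\phi\alpha(\gamma x).
\]
The Wronskian $FG'-F'G$ has logarithmic derivative $2/r=2h'/h$, and it is asymptotic to $\sqrt5Ax^2$ at $0$. So it equals $\sqrt5Ah(x)^2$. At $x=1$ it equals $G'(1)$. Since $h(1)=e^{-\gamma}\sinh\gamma/\gamma$, we get
\[
\sqrt5A=G'(1)/h(1)^2=\cM(\gamma).
\]
By Euler's integral for ${}_2F_1$, $G'(1)$ is a positive multiple of
\[
\int_0^1(y(1-y))^{\phi-1}(1+\phi-zy)(1-zy)^{-\phi-1}dy,
\]
which is positive because $z<1$. The case $\gamma=0$ follows by continuity, and $\cM(0)=1+\phi$.
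\end{proof}

\subsection{Near ties}

The bounds of Section~\ref{s2} say nothing when $D$ comes close to zero without a clear crossing. We show that such heights are negligible. This is where $\theta<1/2$ is used.

Let $\ell_0$ be a large power of $2$, and let $\Lambda\in[\Gamma/2,\Gamma]$. Cover $[\ell_0,\Lambda]$ by the blocks $I_L:=[L,\min\{2L,\Lambda\}]$, where $L$ runs over the powers of $2$ in $[\ell_0,\Lambda)$. Define the events
\[
\mathcal B_L:=\Bigl\{\bigl|\min_{I_L}D\bigr|\le\sqrt L\Bigr\}\cup\Bigl\{\nu(\max I_L)>e^{\sqrt L/4}\Bigr\}.
\]
We call $L$ \emph{good} when $\mathcal B_L$ does not occur. A condition imposed on an empty interval holds by convention.

\begin{lemma}[Near ties are negligible]\label{ties}
We have
\[
\sum_L\EE\Bigl[\bigl(\mathbf 1_{\mathcal B_L}+e^{-\sqrt L/2}\bigr)\,\mathbf 1\{D>0\text{ on }[4L,\Lambda]\}\Bigr]\le C\ell_0^{\theta-1/2}\,\Gamma^{-\theta}.
\]
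\end{lemma}

\begin{proof}
The process $D$ is piecewise linear. Its minimum over $I_L$ is therefore attained at an endpoint or at a jump time of $v$. By Lemma~\ref{tele}, $\PP(|D(\ell)|\le\sqrt L)\le CL^{-1/2}$ for $\ell\in I_L$, and the jump rate on $I_L$ is at most $C/L$. By the compensation formula, the expected number of jumps in $I_L$ at which $|D|\le\sqrt L$ is at most $CL^{-1/2}$. Together with \eqref{wald} and Markov's inequality, this gives $\PP(\mathcal B_L)\le CL^{-1/2}$.

By \eqref{embed}, $\mathcal B_L\in\cG_{4L}$. So by \eqref{sb} the term with index $L$ is at most $CL^{-1/2}(L/\Gamma)^\theta$. This also holds when $4L>\Lambda$. The sum is geometric.
\end{proof}

\section{Equation of state}\label{s4}

We now combine the bounds of Section~\ref{s2} with the survival probability of Section~\ref{s3}. Recall $\delta$ and $\cM$ from \eqref{tk} and \eqref{cM}.

\begin{theorem}[Equation of state]\label{main}
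Consider the classical or the quantum model, and let $m$ be $\mf$ or $m^+$. For every Lipschitz function $\psi:[0,1]\to\RR$ with $\psi(0)=0$ there is a constant $\mu_\psi$, depending only on $\psi$, the model and the law of the couplings, with the following property. If $H\downarrow0$ and $\beta\to\beta_c$ in such a way that $\delta\log(1/H)\to\gamma\in\RR$, then
\[
\bigl(\log\tfrac1H\bigr)^{\theta}\;\EE\,\psi\bigl(m(\beta,H)\bigr)\longrightarrow\mu_\psi\,\cM(\gamma).
\]
If $\psi$ is strictly increasing, then $\mu_\psi>0$. In particular \eqref{eos} holds.
\end{theorem}

\begin{proof}
We may assume that $\psi$ is increasing, since it is a difference of two increasing functions of the same kind. We have $\lambda\Gamma\to\gamma$, so \eqref{window} holds with $K=|\gamma|+1$. Fix a large power of two $\ell_0$, and put
\[
W:=\psi(M_{4\ell_0}),\qquad \mathcal E_\Lambda:=\{D>0\text{ on }[\ell_0,\Lambda]\}.
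\]
Below, $C$ does not depend on $\ell_0$. The terms $o(1)$ vanish as $\Gamma\to\infty$ with $\ell_0$ fixed, uniformly in $\beta$ subject to \eqref{window}.

\emph{Upper bound.} Take $\Lambda=\Gamma':=\Gamma-3\sqrt\Gamma$. Suppose that $\mathcal E_{\Gamma'}$ fails, and let $L$ be the largest index with $\min_{I_L}D\le0$. Then $D>0$ on $[4L,\Gamma']$.

If $L$ is good, then $\min_{I_L}D<-\sqrt L$. Since $D(0)=0$ and $D$ is $1$-Lipschitz, there is $\ell\in[\sqrt L,\max I_L]$ with $D(\ell)=-\sqrt L$. Proposition~\ref{fup} at this height, with \eqref{embed}, gives
\[
m^+\le Ce^{-3\sqrt L/4}+Ce^{3\sqrt L/2-3\sqrt\Gamma}\le Ce^{-\sqrt L/2}.
\]
So Lemma~\ref{ties} bounds the contribution of the complement of $\mathcal E_{\Gamma'}$.

On $\mathcal E_{\Gamma'}$ we use Proposition~\ref{fup} at height $4\ell_0$. It gives
\[
m^+-M_{4\ell_0}\le C\min\{1,\nu(4\ell_0)^2e^{8\ell_0-\Gamma}\}\le C\nu(4\ell_0)e^{4\ell_0-\Gamma/2}.
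\]
By \eqref{wald}, the right side has expectation $o(1)\,\Gamma^{-\theta}$. Therefore
\begin{equation}\label{U}
\EE\psi(m^+)\le\EE[W;\mathcal E_{\Gamma'}]+\bigl(C\ell_0^{\theta-1/2}+o(1)\bigr)\Gamma^{-\theta}.
\end{equation}

\emph{Lower bound.} Take $\Lambda=\Gamma$. Let $\mathcal E^*$ be the event that $\mathcal E_\Gamma$ occurs, every $L$ is good, and $n^*_\pm>\nu_\pm(4\ell_0)$ for both signs.

If $n^*_+\le\nu_+(4\ell_0)$, then the maximum of $B_+$ at time $\tau_+(\Gamma)$ is at most $4\ell_0+2b$. By Lemma~\ref{tele}, this has probability at most $C\ell_0/\Gamma$. The same holds on the left. With Lemma~\ref{ties} we get
\begin{equation}\label{star}
\PP(\mathcal E_\Gamma\setminus\mathcal E^*)\le\bigl(C\ell_0^{\theta-1/2}+o(1)\bigr)\Gamma^{-\theta}.
\end{equation}
On $\mathcal E^*$, for $\ell\in I_L$ and $\ell_0$ large,
\[
\nu(\ell)^2e^{-2D^S(\ell)}\le e^{8b-3\sqrt L/2}\le e^{-\sqrt{2L}}\le e^{-\sqrt\ell}.
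\]
So Proposition~\ref{flow} applies, and $\psi(\mf)\ge W-Ce^{-\sqrt{\ell_0}/2}$ on $\mathcal E^*$. Since $\PP(\mathcal E^*)\le C(\ell_0/\Gamma)^\theta$ by \eqref{sb},
\begin{equation}\label{Lo}
\EE\psi(\mf)\ge\EE[W;\mathcal E_\Gamma]-\bigl(C\ell_0^{\theta-1/2}+o(1)\bigr)\Gamma^{-\theta}.
\end{equation}

\emph{Separation of heights.} By \eqref{embed}, $W$ is $\cG_{8\ell_0}$-measurable. Condition on this $\sigma$-field and apply Proposition~\ref{surv} and \eqref{asym}. For $\Lambda\in\{\Gamma',\Gamma\}$ we obtain
\[
\EE[W;\mathcal E_\Lambda]=\bigl(\cM(\lambda\Gamma)\,I(\beta,\ell_0)+o(1)\bigr)\Gamma^{-\theta},
\]
where
\[
I(\beta,\ell_0):=\tfrac1{\sqrt5}\,\EE\bigl[W\,g_{v(8\ell_0)}(D(8\ell_0),8\ell_0);\ \mathcal E_{8\ell_0}\bigr]\le C\ell_0^\theta
\]
does not depend on $H$. Define
\[
a^+(\beta,H):=\Gamma^\theta\,\EE\psi(m^+)/\cM(\lambda\Gamma),
\]
and define $a^{\mathrm f}$ in the same way from $\mf$. By \eqref{U}, \eqref{Lo} and $\mf\le m^+$, both numbers are within $C\ell_0^{\theta-1/2}+o(1)$ of $I(\beta,\ell_0)$.

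\emph{Convergence.} Given $\epsilon>0$, choose first $\ell_0$ large and then $H_0$ small. For each $\beta$, the numbers $a^+(\beta,H)$ and $a^{\mathrm f}(\beta,H)$, with $H\le H_0$ subject to \eqref{window}, then differ from each other by at most $\epsilon$. Taking $\beta=\beta_c$, we see that $a^+(\beta_c,H)$ and $a^{\mathrm f}(\beta_c,H)$ have a common finite limit $\mu_\psi$. It is within $\epsilon$ of their values at $H_0$.

The magnetization of a strip is continuous in $\beta$. As monotone limits, $a^+(\cdot,H_0)$ is upper semicontinuous and $a^{\mathrm f}(\cdot,H_0)$ is lower semicontinuous. If $(\beta,H)$ satisfies \eqref{window} and $H\le H_0$, then so does $(\beta,H_0)$. Hence, in the limit of the statement,
\begin{align*}
\limsup a^+(\beta,H)&\le a^+(\beta_c,H_0)+\epsilon\le\mu_\psi+2\epsilon,\\
\liminf a^{\mathrm f}(\beta,H)&\ge a^{\mathrm f}(\beta_c,H_0)-\epsilon\ge\mu_\psi-2\epsilon.
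\end{align*}
Since $\epsilon$ is arbitrary and $\cM(\lambda\Gamma)\to\cM(\gamma)$, the convergence follows.

\emph{Positivity.} Let $\beta=\beta_c$. By Brownian scaling, $\EE[g_{v(\ell_0)}(D(\ell_0),\ell_0);D(\ell_0)>0]=c\,\ell_0^\theta$ with $c>0$. So \eqref{asym} gives $\PP(\mathcal E_\Gamma)\ge(c\,\ell_0^\theta-o(1))\Gamma^{-\theta}$. For a fixed large $\ell_0$, \eqref{star} then gives $\liminf\Gamma^\theta\PP(\mathcal E^*)>0$. On $\mathcal E^*$ we have $\mf\ge c(\ell_0)$, by Proposition~\ref{flow}. Thus $\mu_\psi>0$ when $\psi$ is strictly increasing.
\end{proof}

Taking $\beta=\beta_c$ and $\psi(x)=x^p$ we obtain the following.

\begin{corollary}[Critical isotherm]
For every $p\ge1$ there is $C_p\in(0,\infty)$ such that, as $H\downarrow0$,
\[
\EE\bigl[m(\beta_c,H)^p\bigr]\sim C_p\,\bigl(\log\tfrac1H\bigr)^{-(3-\sqrt5)/2}.
\]
\end{corollary}

\section{Appendix}\label{app}

We prove Lemma~\ref{ff}. We use the standard diagonalization of quadratic fermion operators and Wick's formula \cite{SML}.

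\parrafo{Majorana operators.} Set $Z_{-n_--1}=1$, and keep $Z_{n_++1}$ as a conserved spin. Put $U_{2x}:=X_x$ and $U_{2x+1}:=Z_xZ_{x+1}$, for indices from $-2n_--1$ to $2n_++1$. Define
\[
\omega_{-2n_--1}:=\prod_{x=-n_-}^{n_++1}X_x,\qquad \omega_{k+1}:=-i\omega_kU_k.
\]
The $\omega_k$ are anticommuting self-adjoint involutions, $U_k=i\omega_k\omega_{k+1}$, and $Z_0$ equals $\prod_{k\le0}\omega_k$ up to a phase. In the basis $(-i)^k\omega_k$, conjugation by $e^{yU_k}$ acts as $e^{2yE_k}$. We call this its one particle matrix.

Suppose that a self-adjoint quadratic operator generates the one particle group of a real symmetric invertible matrix $\mathsf Q$. Then its top eigenvalue is simple, and the gap below it is the least modulus of an eigenvalue of $\mathsf Q$. Up to diagonal phases, the covariance of the $\omega_k$ in the top eigenvector is $\sgn\mathsf Q$. By Wick's formula, the expectation of $Z_0$ has modulus $|\det(\sgn\mathsf Q)_{\sL\sL}|^{1/2}$.

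In our models the top eigenvector has $Z_{n_++1}=1$. Indeed, the partition function with two plus boundaries is at least the one with opposite boundaries, by the high temperature expansion.

\parrafo{Quantum model.} Minus the Hamiltonian is $\sum_kt_kU_k$, so $\mathsf Q=2\sh$. The matrix $\sh$ and its two diagonal blocks are invertible, being tridiagonal of even size with zero diagonal and nonzero $t_k$. Take $\sA=\sh$, $\su=e_0$ and $\sv=e_1$. This gives (i), and iterating Schur's formula gives (ii). The gap is at least $2/\|\sh^{-1}\|$, and first order perturbation theory gives (iii).

\parrafo{Classical model.} Up to a scalar, the row transfer matrix is $V_{\rm odd}V_{\rm even}$. The two factors are the products of $e^{y_kU_k}$ over odd and even $k$, where $\tanh y_k=t_k$. The one particle matrix of $e^{y_kU_k}$ is $R_k:=(1+t_kE_k)(1-t_kE_k)^{-1}$. Splitting $\sh$ in the same way,
\begin{equation}\label{RR}
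R_{\rm odd}R_{\rm even}-1=2(1-\sh_{\rm odd})^{-1}\,\sh\,(1-\sh_{\rm even})^{-1}.
\end{equation}
So $1$ is not an eigenvalue of $R_{\rm odd}R_{\rm even}$, and the same holds for each half of the strip. If $e^{-\varepsilon}$ is the largest eigenvalue below $1$, then \eqref{RR} gives $(1-e^{-\varepsilon})^{-1}\le2\|\sh^{-1}\|$. The symmetric transfer matrix $V_{\rm odd}^{1/2}V_{\rm even}V_{\rm odd}^{1/2}$ shows that the covariance of $\sigma_{0,0}$ and $\sigma_{x,y}$ is at most $e^{-\varepsilon|y|}$. Summing over $x$ and $y$ gives (iii).

For a positive definite matrix $\sT$ write $\Cay\sT:=(\sT-1)(\sT+1)^{-1}$, which has the same sign as $\log\sT$. Let $\sB=\Cay\sT$, and let $\sV$ be symmetric with $\|\sV\|<1$ and $\sV\sB\sV=0$. Then
\begin{equation}\label{add}
\Cay\bigl(\sT^{1/2}(1+\sV)(1-\sV)^{-1}\sT^{1/2}\bigr)=\sB+(1-\sB^2)^{1/2}\,\sV\,(1-\sB^2)^{1/2}.
\end{equation}
To see this, note that
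\[
\sT^{-1}+(1+\sV)(1-\sV)^{-1}=2(1+\sB)^{-1}(1+\sB\sV)(1-\sV)^{-1}.
\]
Since $(\sB\sV)^2=0$, twice the inverse of this matrix is $(1+\sB)-(1+\sB)\sV(1+\sB)$. Multiply on both sides by $\sT^{-1/2}$, and use $\Cay\sT'=1-2(1+\sT')^{-1}$ for the matrix $\sT'$ on the left of \eqref{add}.

Let $V'$ be $V_{\rm even}$ without the factor $k=0$, and put $T_0:=V'^{1/2}V_{\rm odd}V'^{1/2}$. The transfer matrix is conjugate to $T_0^{1/2}e^{y_0U_0}T_0^{1/2}$ by operators that commute with $Z_0$. So $M$ is the expectation of $Z_0$ in the top eigenvector of the latter.

The one particle matrix $\sT_0$ of $T_0$ preserves $\sL$ and $\sR$, and $\chi\sT_0\chi=\sT_0^{-1}$. Hence $\Cay\sT_0=:\sA_\sL\oplus\sA_\sR$ anticommutes with $\chi$. Its diagonal is therefore zero, and $E_0(\Cay\sT_0)E_0=0$. Now \eqref{add} with $\sV=t_0E_0$ gives (i), with
\[
\su:=(1-\sA_\sL^2)^{1/2}e_0,\qquad \sv:=(1-\sA_\sR^2)^{1/2}e_1.
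\]

It remains to prove (ii). On the span of $(e_j)_{j\ge k}$ let $\sT_k:=\Pi^{1/2}\Pi'\Pi^{1/2}$. Here $\Pi'$ is the product of the $R_j$ with $j\ge k$ of the parity of $k$, and $\Pi$ is the product of the other $R_j$ with $j>k$. Put $\sB_k:=\Cay\sT_k$ and
\[
a_k:=\eta\,e_k^T(1-\sB_k^2)(\sB_k^2+\eta^2)^{-1}e_k.
\]
Then $a_1=a_\sR$ and $a_{2n_++2}=1/\eta$.

Extend $\sT_{k+1}$ by the identity on $e_k$. Then $\sT_k$ is conjugate to $\sT_{k+1}^{1/2}R_k\sT_{k+1}^{1/2}$ by matrices that fix $e_k$ and preserve its orthogonal complement. Such conjugations do not change the $(k,k)$ entry of a function of $\sT_k$. So \eqref{add} and Schur's formula give
\[
\eta\,e_k^T(\sB_k^2+\eta^2)^{-1}e_k=\frac1{\eta+t_k^2a_{k+1}},\qquad\text{that is,}\qquad a_k=\frac{1+\eta^2}{\eta+t_k^2a_{k+1}}-\eta.
\]
Write $a_k=(1+\eta^2)^{-1/2}/(s+x_k)$ with $s=\eta/\sqrt{1+\eta^2}$. The recursion becomes
\[
x_k=\frac{t_k^2}{(1-t_k^2)s+x_{k+1}},\qquad x_{2n_++2}=0,
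\]
which is the continued fraction \eqref{cf}. The left side is symmetric.\qed

\end{document}
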